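\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsfonts,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\Hy}{\mathbb H}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CF}{\mathcal F}
\newcommand{\CM}{\mathcal M}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
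\newcommand{\cb}{\mathrm{cb}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Mat}{\operatorname{Mat}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{From Schur multipliers to the failure of de Leeuw's restriction theorem via quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given $1<p<\infty$ with $p\ne2$, we exhibit a completely bounded Fourier multiplier on the
noncommutative $L^p$-space of $\SL_2(\R)\ltimes\Mat_2(\R)$, with real-analytic symbol, whose
restriction to a lattice is unbounded. Hence de Leeuw's restriction theorem does not extend to all
locally compact groups. When $3/2<p<3$, we prove that it also fails for the lattice $\PSL_2(\Z[i])$
of the simple group $\PSL_2(\C)$. We show moreover that the transference between Schur and Fourier
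multipliers fails on free groups and on $\SL_2(\R)$, for all $p\ne2$ at once.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A continuous Fourier multiplier of $L^p(\R^n)$ remains a multiplier, of no larger norm, when it is
restricted to a closed subgroup. This theorem of de Leeuw \cite{dL} can be formulated for any
unimodular locally compact group $G$, with $L^p(\R^n)$ replaced by the noncommutative $L^p$-space
$L^p(\hat G)$ of the group von Neumann algebra. Whether it holds in this generality is a basic
question of noncommutative harmonic analysis. The case of main interest is that of a lattice in a Lie
group, because multipliers are much easier to produce on the Lie group.

The first general result is due to Caspers, Parcet, Perrin and Ricard \cite{CPPR}. They proved the
restriction theorem for a discrete subgroup $\Gamma$ when $G$ has small neighborhoods of the identity
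which are almost invariant under conjugation by $\Gamma$. This covers amenable $\Gamma$. Caspers,
Janssens, Krishnaswamy-Usha and Miaskiwskyi \cite{CJKM} then obtained a local version without this
hypothesis, at the price of a constant which depends on the support of the symbol.

A second question concerns \emph{transference}. Besides the Fourier multiplier $T_m$, a symbol $m$
defines a Schur multiplier $S_m$ on the Schatten class $S_p(L^2(G))$, which multiplies operator
kernels by $m(gh^{-1})$. For $p=\infty$ the two maps have the same completely bounded norm
\cite{BF1}. For $1<p<\infty$ this was proved for amenable groups by Neuwirth and Ricard \cite{NR}
and by Caspers and de la Salle \cite{CS}. There are also a version for amenable actions \cite{GP} and
local versions, starting with \cite{PRS}. To our knowledge, no counterexample to restriction or to
transference was known.

The two questions are linked by a class of groups coming from the quantization of locally compact
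groups. Let $G=Q\ltimes V$ with $V$ Abelian. If $Q$ has a free orbit of full measure in $\hat V$, then
$W^*(G)$ is a type I factor, however far $Q$ is from being amenable, and functions on $G$ are
quantized into operator kernels on $Q\times Q$ \cite{BGNT}. Gayral and Marie \cite{GM} twisted this
picture by a $2$-cocycle inflated from $Q$, and found that it acts on kernels by mere pointwise
multiplication \cite[Proposition 3.4]{GM}. We apply this idea to a symbol in place of a cocycle: the
Fourier multiplier on $G$ of a symbol inflated from $Q$ is a Schur multiplier on $Q$. Thus any
failure of transference on $Q$ produces a failure of restriction on $G$.

We answer both questions in the negative. First, the function $i^{|g|}$ on a non-Abelian free group
and the function $(\|g\|^2+2)^{i}$ on $\SL_2(\R)$ are completely bounded Schur multipliers for all
$1<p<\infty$, and they are bounded Fourier multipliers for $p=2$ only (Theorem \ref{transference}).
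Our main result (Theorem \ref{main}) is that restriction to a lattice fails in the connected group
$\SL_2(\R)\ltimes\Mat_2(\R)$ for every $p\ne2$, and in the simple group $\PSL_2(\C)$ for $3/2<p<3$,
$p\neq 2$. For the latter, the type I factor is that of the Borel subgroup $\C^*\ltimes\C$. It reduces
a family of Fourier multipliers to scalar singular integrals on the unitary dual. The range $p\ge3$
for simple groups is not settled here.

Several ingredients are borrowed. Radial test functions were used by Bo\.zejko and Fendler
\cite{BF2} to show that Fourier series on free groups can diverge in $L^p$. The upper bound in
Proposition \ref{quant} is, for $p$-multipliers and free dual actions, the mechanism behind the
theorem of Gonz\'alez-P\'erez on amenable actions \cite{GP}. The Bessel transform of Subsection
\ref{BT} is the one of the Kuznetsov sum formula \cite{BM}; we prove what we need about it.

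\section{Generalities}

\subsection{Notations}

Groups are second countable and, with the exception of Example \ref{borel}, unimodular. We write
$\lambda$ for the left regular representation of $G$ and $W^*(G)=\lambda(G)''$. The Plancherel trace
satisfies $\tau(\lambda(f)^*\lambda(f))=\|f\|_2^2$, and we put $L^p(\hat G):=L^p(W^*(G),\tau)$. The
Schatten classes are denoted by $S_p$, and by $S_p^n$ in dimension $n$. Throughout, $1<p<\infty$ and
$p'$ is the conjugate exponent. The letter $C$ stands for a constant which may depend on $p$ and may
change from line to line. Finally, $\F_2$ is the free group on two generators $a,b$, with word length
$|\cdot|$.

\subsection{Fourier multipliers}

A symbol $m\in C_b(G)$ defines an operator on $L^2(\hat G)$ by
$$
T_m\lambda(f):=\lambda(mf),\quad\forall f\in L^2(G).
$$
Let $\|T_m\|_p\in[0,\infty]$ be its norm on $L^2(\hat G)\cap L^p(\hat G)$ for the $L^p$-norm. Let
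$\|T_m\|_{p,\cb}$ be the supremum over $n$ of the corresponding norms of $\mathrm{id}\otimes T_m$ on
$L^p(\Mat_n(\C)\otimes W^*(G))$. We use three standard facts.

\begin{enumerate}
\item[(F1)] Both norms are unchanged when $p$ is replaced by $p'$. Indeed, the adjoint of $T_m$ is
$T_{\bar m}$, and $\lambda(f)\mapsto\lambda(\bar f)$ is a trace-preserving antilinear automorphism.
\item[(F2)] Let $p\ge2$ and let $\Omega$ be an open subset of full measure in a Lie group $G$. Then
$\lambda(C_c^\infty(\Omega))$ is dense in $L^2(\hat G)\cap L^p(\hat G)$. For $\Omega=G$ this follows
from the Kaplansky density theorem. The general case follows by Hahn--Banach, since by the
Hausdorff--Young inequality \cite{Ku} the elements of $L^2(\hat G)+L^{p'}(\hat G)$ act on
$\lambda(C_c^\infty(G))$ by integration against functions.
\item[(F3)] On a discrete group, $\|T_m\|_p$ can be computed on finitely supported functions. Hence it
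is lower semicontinuous for pointwise convergence of symbols, and it does not increase when $m$ is
restricted to a subgroup.
\end{enumerate}

\subsection{Schur multipliers}

Let $M$ be a bounded function on $X\times X$, for a set $X$. We let $\|S_M\|_{p,\cb}$ be the supremum,
over all finite families $x_1,\dots,x_n\in X$ with repetitions allowed, of the norm on $S_p^n$ of
entrywise multiplication by $(M(x_j,x_k))_{j,k}$. This quantity does not increase under pointwise
limits, under multiplication of $M(x,y)$ by unimodular functions of $x$ or of $y$, or under
substitution of arbitrary maps in the two variables.

Suppose that $X$ is a second countable locally compact space with a Radon measure of full support,
and that $M$ is continuous. By \cite[Theorem 1.19]{LS}, $\|S_M\|_{p,\cb}$ is then the completely
bounded norm on $S_p(L^2(X))$ of multiplication of kernels by $M$. For $m\in C_b(G)$ we write $S_m$ for
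the multiplier with symbol $m(gh^{-1})$. It is proved in \cite{NR,CS} that
\begin{equation}\label{easy}
\|S_m\|_{p,\cb}\le\|T_m\|_{p,\cb},\quad\text{with equality if $G$ is amenable.}
\end{equation}

Two classical inequalities will supply bounded multipliers. The first is the boundedness of
noncommutative martingale transforms, due to Pisier and Xu \cite{PX}. If $E_0,\dots,E_N$ are the
trace-preserving conditional expectations onto a decreasing chain of unital $*$-subalgebras of a
matrix algebra, then
\begin{equation}\label{mart}
\Big\|\sum_{k<N}c_k(E_k-E_{k+1})x\Big\|_p\le C\max_k|c_k|\,\|x\|_p,
\end{equation}
with $C$ depending only on $p$. The second is the Mikhlin theorem with values in the UMD space $S_p$
\cite[Chapter 5]{HNVW}. For a smooth function $m$ on $\R^n$, it gives
\begin{equation}\label{mikh}
\|T_m\|_{p,\cb}\le C_{p,n}\max_{|\alpha|\le n}\sup_\xi|\xi|^{|\alpha|}|\partial^\alpha m(\xi)|.
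\end{equation}
The UMD property also means that the Riesz projections are bounded on $L^p(\R;S_p)$.

\subsection{The class of groups}

Let $G=Q\ltimes V$, where $V$ is Abelian and the unimodular group $Q$ preserves its Haar measure. As
in \cite{BGNT,GM}, we write $e^{i\langle\xi,v\rangle}$ for the pairing of $\hat V$ with $V$,
$q^\flat\xi$ for the dual action, and $\CF_V$ for the unitary Fourier transform in the variable $v$.
The dual orbit condition of these papers is replaced by its fibered version.

\begin{assumption}\label{orbit}
There are a Borel set $Y\subset\hat V$ and a $\sigma$-finite measure $dy$ on $Y$ such that
$(q,y)\mapsto q^\flat y$ is an isomorphism of measure spaces, modulo null sets, from
$(Q\times Y,dq\,dy)$ onto $(\hat V,d\xi)$.
\end{assumption}

\begin{example}\label{SL2}
Let $Q=\SL_2(\R)$ act on $V=\Mat_2(\R)$ by left multiplication. Under the usual identification of
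$\hat V$ with $V$, the element $q$ acts on $\hat V$ by left multiplication by its inverse transpose.
The assumption holds with $Y=\{\operatorname{diag}(1,y):y\neq0\}$ and a multiple of the measure
$|y|\,dy$.
\end{example}

\begin{example}\label{borel}
The Borel subgroup $\C^*\ltimes\C$ of $\PSL_2(\C)$ satisfies the original condition of
\cite{BGNT,GM}, with a single dual orbit. Its von Neumann algebra is $B(L^2(\C))$, and every principal
series representation of $\PSL_2(\C)$ restricts to the same irreducible representation of it. This
dictates the realization of the principal series in Proposition \ref{kirillov}.
\end{example}

\section{Quantization of \texorpdfstring{$L^p$}{Lp}-multipliers}

\subsection{A class of symbols}

We start from radial functions on negatively curved spaces. In both cases below, $d$ is the distance
and $o$ is a base point.

\begin{definition}\label{symbols}
(1) Let $Q$ be a unimodular group acting continuously, properly and transitively on the vertices of an
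$(\ell+1)$-regular tree, $\ell\ge2$. For $z\in\C^*$ we set
$$
w_z(g):=z^{d(o,go)}.
$$
(2) Let $Q$ be $\SO_0(n,1)$ with $n\geq2$, $\SL_2(\R)$ or $\SL_2(\C)$, acting on the corresponding real
hyperbolic space $\Hy^n$. For $t\in\R$ we set
$$
m_t(g):=\cosh^{2it}\big(d(o,go)/2\big).
$$
\end{definition}

Case (1) includes $\PGL_2$ of a non-Archimedean local field, and $\F_2$, for which $w_z(g)=z^{|g|}$.
On $\SL_2(\R)$ and $\SL_2(\C)$, with $\|\cdot\|$ the Hilbert--Schmidt norm and the standard base point,
we have
\begin{equation}\label{HS}
m_t(g)=\Big(\frac{\|g\|^2+2}{4}\Big)^{it}.
\end{equation}

\begin{proposition}\label{schur}
On a tree, the function $z^{d(x,y)}$ has finite Schur norm $\|\cdot\|_{p,\cb}$, uniformly in $z\in\T$.
On $\Hy^n$, the same holds for $\cosh^{2it}(d(x,y)/2)$, uniformly for $t$ in a bounded set. In
particular $\|S_{w_z}\|_{p,\cb}<\infty$ for $z\in\T$ and $\|S_{m_t}\|_{p,\cb}<\infty$ for $t\in\R$.
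\end{proposition}

\begin{proof}
On a tree, let $(x|y)$ be the length of the common part of the geodesics $[o,x]$ and $[o,y]$. Then
$$
z^{d(x,y)}=z^{d(o,x)}\,z^{d(o,y)}\,z^{-2(x|y)},
$$
so only the last factor matters. Fix a finite family of vertices. For $k\ge0$, the condition
``$x=y$ or $(x|y)\ge k$'' is an equivalence relation, which becomes finer as $k$ grows. Schur
multiplication $E_k$ by its indicator function is the trace-preserving conditional expectation onto a
block-diagonal subalgebra, and these subalgebras decrease. The symbol of $E_k-E_{k+1}$ is the
indicator function of ``$x\neq y$ and $(x|y)=k$''. For $N$ large, the multiplier with symbol
$z^{-2(x|y)}$ is therefore
$$
\sum_{k<N}z^{-2k}(E_k-E_{k+1})+DE_N,
$$
where $D$ is left multiplication by a diagonal unitary. We conclude by \eqref{mart}.

Realize $\Hy^n$ as the half-space $\{x\in\R^n:x_n>0\}$, and let $\bar y$ be the reflection of $y$ in
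the boundary. Then
\begin{equation}\label{cosh}
\cosh^2\big(d(x,y)/2\big)=\frac{|x-\bar y|^2}{4x_ny_n}.
\end{equation}
By \eqref{easy} and \eqref{mikh}, the functions $(\delta+|x-y|^2)^{it}$ on $\R^n\times\R^n$ have Schur
norms bounded uniformly in $\delta>0$ and in bounded $t$. Substitute $\bar y$ for $y$, let
$\delta\to0$, and multiply by $(4x_ny_n)^{-it}$.

The last assertion follows from $d(o,gh^{-1}o)=d(g^{-1}o,h^{-1}o)$.
\end{proof}

\subsection{The failure of transference}

On radial functions, these symbols act essentially by translating the spectral parameter. A translation
can move mass from the bulk of the spectrum to its edge, where the Plancherel density vanishes.

\begin{proposition}\label{fourier}
Let $p\ne2$. Then $\|T_{w_z}\|_p=\infty$ for $z\in\T\setminus\{\pm1\}$, and $\|T_{m_t}\|_p=\infty$ for
$t\ne0$.
\end{proposition}

\begin{proof}
By (F1) we may take $p>2$. In both cases we find $f_\eps\in L^2(Q)$, for small $\eps>0$, such that, with
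$m$ the symbol in question and with constants independent of $\eps$,
\begin{equation}\label{test}
\|\lambda(f_\eps)\|_p\le C\eps^{1/p-1},\qquad \|\lambda(mf_\eps)\|_p\ge C^{-1}\eps^{3/p-2}.
\end{equation}
The ratio is then at least $C^{-2}\eps^{2/p-1}$, which is unbounded.

For the tree, give measure one to the stabilizer $K$ of $o$, and set $e=\lambda(1_K)$. Let
$A\in eW^*(Q)e$ be convolution by the indicator function of $\{g:d(o,go)=1\}$. Its distribution under
$\tau$ is the spectral measure of the adjacency operator of the tree, namely \cite{Ke}
$$
\frac{\ell+1}{2\pi}\,\frac{\sqrt{4\ell-x^2}}{(\ell+1)^2-x^2}\,dx,\qquad |x|\le2\sqrt\ell.
$$
For $0<|\zeta|<\ell^{-1/2}$ we have $w_\zeta\in L^2(Q)$. Summing $\zeta^{d(o,\cdot)}$ over the
neighbors of a vertex gives
$$
\lambda(w_\zeta)=(\zeta^{-1}-\zeta)\,\big(\Lambda(\zeta)-A\big)^{-1}e,\qquad
\Lambda(\zeta):=\zeta^{-1}+\ell\zeta.
$$
Write $z=e^{i\theta}$ and take $f_\eps=w_\zeta$ with $\zeta=\ell^{-1/2}e^{-\eps-i\theta}$. The number
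$\Lambda(\zeta)=2\sqrt\ell\cosh(\eps+i\theta)$ has imaginary part of modulus at least
$\eps|\sin\theta|$. As the density is bounded, the first inequality in \eqref{test} follows. Next,
$w_zf_\eps=w_{|\zeta|}$ and $\Lambda(|\zeta|)=2\sqrt\ell\cosh\eps$. The interval
$[2\sqrt\ell-\eps^2,2\sqrt\ell]$ has measure of order $\eps^3$, and on it
$|\Lambda(|\zeta|)-x|\le C\eps^2$. This gives the second inequality.

For $\Hy^n$, put $\varrho=(n-1)/2$. Up to normalization, a radial function $f\in L^2(Q)$ satisfies
\cite[Chapter IV]{He}
$$
\|\lambda(f)\|_p^p=\int_\R|\hat f(\xi)|^p\,\Big|\frac{\Gamma(\varrho+i\xi)}{\Gamma(i\xi)}\Big|^2d\xi,
\qquad \hat f(\xi)=\int_{\Hy^n}f(x)\,x_n^{\varrho+i\xi}\,\frac{dx}{x_n^n},
$$
whenever the last integral converges absolutely. Here $o=(0,\dots,0,1)$. For $\Re w>0$, let
$\vf_w=\cosh^{-2(\varrho+w)}(d(o,\cdot)/2)$, which is in $L^2$. We insert \eqref{cosh} and integrate
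first over $\R^{n-1}$ and then over $x_n$. Both are beta integrals, and they give
$$
\hat\vf_w(\xi)=\frac{4^{\varrho+w}\pi^\varrho\,\Gamma(w)}{\Gamma(\varrho+w)\,\Gamma(2w)}\,
\Gamma(w+i\xi)\,\Gamma(w-i\xi).
$$
Take $f_\eps=\vf_{\eps+it}$, so that $m_tf_\eps=\vf_\eps$. Since $t\neq0$, we have
$|\hat f_\eps(\xi)|\le Ce^{-|\xi|}(\eps+||\xi|-|t||)^{-1}$, while the density grows polynomially. This
is the first inequality in \eqref{test}. For $|\xi|\le\eps$ we have
$|\hat\vf_\eps(\xi)|\ge C^{-1}\eps^{-2}$ and the density is comparable to $\xi^2$. This is the second.
\end{proof}

\begin{theorem}\label{transference}
Let $Q$ be one of the groups of Definition \ref{symbols}, or a countable discrete group containing
$\F_2$. There is $m\in C_b(Q)$ such that
$$
\|S_m\|_{p,\cb}<\infty\ \ \text{for all }1<p<\infty,\qquad
\|T_m\|_p=\infty\ \ \text{for all }p\ne2.
$$
In particular, for any fixed $p\ne2$, a finitely generated linear group is amenable if and only if
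$\|S_m\|_{p,\cb}<\infty$ implies $\|T_m\|_p<\infty$ on it.
\end{theorem}

\begin{proof}
For the groups of Definition \ref{symbols}, take $w_i$ or $m_1$ and use Propositions \ref{schur} and
\ref{fourier}. If $Q\supset\F_2$, extend $w_i$ by zero. The resulting Schur multiplier is the
conditional expectation onto the blocks given by the cosets of $\F_2$, followed by $S_{w_i}$ on each
block, so its norm is unchanged. The Fourier multiplier is unbounded by (F3). The last assertion follows
from \eqref{easy} and from the Tits alternative \cite{Ti}.
\end{proof}

\subsection{The quantization map}

Let $G=Q\ltimes V$ satisfy Assumption \ref{orbit}. For $y\in Y$, consider the induced representation
used in \cite{BGNT,GM},
$$
\pi_y(q,v)\zeta(q_0)=e^{-i\langle q_0^\flat y,v\rangle}\,\zeta(q^{-1}q_0),\quad\forall\zeta\in L^2(Q).
$$
These papers quantize by the Kohn--Nirenberg map, which is equivariant for translations. We need a map
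which respects convolution, so we use the integrated form $\Op(f):=(\pi_y(f))_{y\in Y}$. Its kernel is
again a partial Fourier transform followed by a change of variables:
\begin{equation}\label{kernel}
K_y(f)(q_0,q_1)=(\CF_Vf)(q_0q_1^{-1},q_0^\flat y).
\end{equation}

\begin{proposition}\label{quant}
Let $m\in C_b(Q)$ and let $\tilde m(q,v):=m(q)$. Then
$$
\|T_{\tilde m}\|_{p,\cb}=\|S_m\|_{p,\cb},
$$
where the Fourier multiplier is taken on $G$ and the Schur multiplier on $Q$.
\end{proposition}

\begin{proof}
Let $\CM=L^\infty(Y)\bar\otimes B(L^2(Q))$, with the trace $\int dy\otimes\operatorname{Tr}$. By
Assumption \ref{orbit}, the map $(y,q_0,q_1)\mapsto(q_0q_1^{-1},q_0^\flat y)$ is an isomorphism of
measure spaces. Hence \eqref{kernel} extends $\Op$ to a unitary from $L^2(G)$ onto $L^2(\CM)$.

This unitary respects products and adjoints. It turns the left and right regular representations into
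left and right multiplications by elements of $\CM$. So it carries $W^*(G)$ into the left action of
$\CM$, and the commutant of $W^*(G)$ into the right action. Both inclusions are therefore equalities,
and $\lambda(f)\mapsto\Op(f)$ extends to a trace-preserving isomorphism $W^*(G)\simeq\CM$. Finally,
\eqref{kernel} shows that
$$
K_y(\tilde mf)(q_0,q_1)=m(q_0q_1^{-1})\,K_y(f)(q_0,q_1).
$$
Thus $T_{\tilde m}$ becomes $\mathrm{id}\otimes S_m$ on $L^p(Y;S_p(L^2(Q)))$.
\end{proof}

We now carry out the analogous computation for $G=\PSL_2(\C)$. Let $\CC=\C/2\pi i\Z$. Its dual group is
$\Xi=\R\times\Z\subset\R^2$, with characters
$$
e_\xi(r+i\vartheta)=e^{i(\rho r+n\vartheta)},\qquad \xi=(\rho,n).
$$
We let $d\xi$ be the Haar measure of $\Xi$ and put $d\mu(\xi)=|\xi|^2d\xi$. Define a character
$\omega_\xi$ of $\C^*$ by $\omega_\xi(e^\zeta)=e_\xi(\zeta)$. The principal series acts on $L^2(\C)$ by
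$$
\pi_\xi(g)F(z)=\omega_\xi\big((cz+d)^2\big)\,|cz+d|^{-2}\,F\Big(\frac{az+b}{cz+d}\Big),\qquad
g^{-1}=\pm\begin{pmatrix}a&b\\c&d\end{pmatrix}.
$$
By the Plancherel theorem of Gelfand and Naimark \cite[Theorem 11.2]{Kn}, the norm $\|\lambda(f)\|_p$
is a constant multiple of the norm of $\xi\mapsto\pi_\xi(f)$ in $L^p(\mu;S_p)$.

The big Bruhat cell $\Omega$, which is open and of full measure, consists of the elements
$$
\pm\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}0&-1/c\\c&0\end{pmatrix}
\begin{pmatrix}1&x'\\0&1\end{pmatrix},\qquad x,x'\in\C,\ c\in\C^*.
$$
Here $c$ is the lower left entry, and the Haar measure is $|c|^2dx\,dc\,dx'$, in terms of Lebesgue
measure on $\C$. Put $\psi(z)=e^{2\pi i\Re z}$ and $\CF h(b)=\int_\C h(y)\psi(-by)\,dy$.

\begin{definition}
The \emph{Bessel transform} of an even function $h\in C_c^\infty(\C^*)$ is
$$
\CB h(\xi):=\int_\CC(\CF h)(2\cosh\zeta)\,e_{2\xi}(\zeta)\,d\zeta,\quad\forall\xi\in\Xi.
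$$
For $f\in C_c^\infty(\Omega)$ and $u,v\in\C^*$, set
$\tilde f(v,c,u)=\int f(x,c,x')\psi(-vx-ux')\,dx\,dx'$. Define an even function
$h_{v,u}\in C_c^\infty(\C^*)$ by
$$
h_{v,u}(y)\,dy=\tilde f(v,c,u)\,dc,\qquad y=\sqrt{uv}/c.
$$
We let $\Op(f)(\xi)$ be the operator on $L^2(\C)$ with kernel $(v,u)\mapsto\CB h_{v,u}(\xi)$.
\end{definition}

\begin{proposition}\label{kirillov}
The operators $\Op(f)(\xi)$ and $\pi_\xi(f)$ are conjugate by a unitary which does not depend on $f$.
Moreover, the kernel of $\Op(|c|^{-2it}f)(\xi)$ is
\begin{equation}\label{twist}
(v,u)\mapsto|v|^{-it}\,|u|^{-it}\,\CB\big(|y|^{2it}h_{v,u}\big)(\xi).
\end{equation}
\end{proposition}

\begin{proof}
The element $(x,c,x')$ sends $F$ to the function
$\omega_\xi(\alpha^2)|\alpha|^{-2}F(-(c\alpha)^{-1}-x')$, where $\alpha=c(z-x)$. Taking $\alpha$ as a
variable in place of $x$, we find
$$
\pi_\xi(f)=\int_{\C^*}\omega_\xi(\alpha^2)\,R_\alpha\,\frac{d\alpha}{|\alpha|^2},\qquad
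R_\alpha(z,z')=\int f\Big(z-\frac\alpha c,\,c,\,-z'-\frac1{c\alpha}\Big)\,dc.
$$
For $|\alpha|\ge1$, the kernel $R_\alpha$ is $O(|\alpha|^{-2})$ and is supported in a set of measure
$O(|\alpha|^2)$. The case $|\alpha|\le1$ is symmetric. Hence
$\|R_\alpha\|_2=O(\min(|\alpha|,|\alpha|^{-1}))$, and the integral converges in $S_2$. The kernel of
$\CF R_\alpha\CF^{-1}$ is
$$
(v,u)\mapsto\int\tilde f(v,c,u)\,\psi\big(-(v\alpha+u\alpha^{-1})/c\big)\,dc.
$$
For $\alpha=e^\zeta\sqrt u/\sqrt v$ this equals $(\CF h_{v,u})(2\cosh\zeta)$. So
$\CF\pi_\xi(f)\CF^{-1}$ has kernel $\omega_\xi(u/v)\,\CB h_{v,u}(\xi)$, and the factor
$\omega_\xi(u/v)$ amounts to conjugation by a multiplication operator. Formula \eqref{twist} follows
from $|c|^{-2}=|y|^2/|uv|$.
\end{proof}

\subsection{The Bessel transform}\label{BT}

Up to two unitaries, the multiplier $|c|^{-2it}$ thus acts on all the entries of the kernel through one
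scalar operator, namely $\CB h\mapsto\CB(|y|^{2it}h)$. We now determine this operator. For
$0\le\Re s<1$, define functions on $\CC$ and their Fourier transforms by
$$
k_s(\zeta):=|2\sinh(\zeta/2)|^{-2s},\qquad\kappa_s(\xi):=\int_\CC k_s\,e_\xi,\qquad
P_s(\xi):=\int_\CC e^{-s|\Re\zeta|}\,e_\xi(\zeta)\,d\zeta.
$$
The integrals converge for $\Re s>0$, and then $P_s(\rho,n)=4\pi s\,\delta_{n,0}/(s^2+\rho^2)$. For
$\Re s=0$ they are taken in the sense of distributions. We shall only need $s$ in the rectangle
$$
\Sigma:=\{\eps+it:0\le\eps\le1/4,\ 1\le t\le2\}.
$$

\begin{lemma}\label{formula}
Let $h\in C_c^\infty(\C^*)$ be even. Then $\phi:=\CB h$ is an even Schwartz function on $\Xi$. There is
a continuous function $\gamma$ on $\Sigma$, independent of $h$, such that for $s\in\Sigma$ with
$\Re s>0$,
$$
\CB(|y|^{2s}h)(\xi)=\gamma(s)\int_\Xi\kappa_s(\xi+\xi')\,\kappa_s(\xi-\xi')\,\phi(\xi')\,d\mu(\xi').
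$$
\end{lemma}

\begin{proof}
Let $H=\CF h$ and $\Phi(\zeta)=H(2\cosh\zeta)$. This is an even Schwartz function on $\CC$, and it is
$i\pi$-periodic because $H$ is even. The first assertion follows. By Fourier inversion, $\Delta\Phi$ is
a constant multiple of $\int_\Xi e_{-2\xi'}\,\phi(\xi')\,d\mu(\xi')$.

The Fourier transform of $|y|^{2s-2}$ is $\pi^{1-2s}\Gamma(s)\Gamma(1-s)^{-1}|b|^{-2s}$. Writing
$|y|^{2s}h=|y|^{2s-2}\cdot|y|^2h$, we get
$$
\CF(|y|^{2s}h)=\gamma_1(s)\,|\cdot|^{-2s}*\Delta H,
$$
with $\gamma_1$ continuous on $\Sigma$. The map $\eta\mapsto b=2\cosh\eta$ is conformal and two-to-one
from $\CC$ onto $\C$, so that $\Delta H(b)\,db=\Delta\Phi(\eta)\,d\eta$. Moreover
$\cosh\zeta-\cosh\eta=2\sinh\frac{\zeta+\eta}2\sinh\frac{\zeta-\eta}2$. Therefore
$$
\CF(|y|^{2s}h)(2\cosh\zeta)=\frac{\gamma_1(s)}2\int_\CC k_s(\zeta+\eta)\,k_s(\zeta-\eta)\,
\Delta\Phi(\eta)\,d\eta.
$$
Insert the expression of $\Delta\Phi$ and integrate against $e_{2\xi}(\zeta)$. All the integrals
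converge absolutely, since $k_s\in L^1(\CC)$. It remains to note that
$$
e_{2\xi}(\zeta)\,e_{-2\xi'}(\eta)=e_{\xi-\xi'}(\zeta+\eta)\,e_{\xi+\xi'}(\zeta-\eta),
$$
and that $(\zeta,\eta)\mapsto(\zeta+\eta,\zeta-\eta)$ is a finite covering of $\CC^2$ which multiplies
the Haar measure by a constant.
\end{proof}

\begin{lemma}\label{kappa}
The following hold uniformly for $s=\eps+it\in\Sigma$.
\begin{enumerate}
\item The difference $\kappa_s-P_s$ is a smooth function on $\Xi$. On $\{|\xi|\ge3\}$, the distribution
$\kappa_s$ is the restriction of a smooth function $\sigma_s$ on $\R^2$ with
$|\partial^\alpha\sigma_s(\xi)|\le C_\alpha(1+|\xi|)^{-2+2\eps-|\alpha|}$. Both functions depend
continuously on $s$ in the $C^\infty$ topology.
\item Convolution by $\kappa_{it}$ and by $P_{it}$ is bounded on $L^p(\Xi,d\xi;S_p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) With $\zeta=r+i\vartheta$ we have $k_s(\zeta)=e^{-s|r|}\,|1-e^{-|r|+i\vartheta}|^{-2s}$. Let
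$\theta\in C_c^\infty(-1,1)$ be even and equal to $1$ near $0$. Then $k_s$ is the sum of
$\theta(|\zeta|)k_s$, of $(1-\theta(r))e^{-s|r|}$, and of a Schwartz function on $\CC$.

The first term is $|\zeta|^{-2s}$ times a smooth compactly supported function, so its Fourier transform
on $\R^2$ is smooth and satisfies the stated bounds. The transform of the second term is supported in
$\{n=0\}$ and differs from $P_s$ by a smooth function. Its product with $s^2+\rho^2$ is the transform of
a smooth compactly supported function, so it is of Schwartz class on $\{|\rho|\ge5/2\}$. The transform
of the third term is of Schwartz class on $\Xi$. Schwartz functions on $\Xi$ extend to Schwartz functions
on $\R^2$, by a continuous linear map, and all three terms depend continuously on $s$. This proves (1).

(2) For $\delta>0$, map $\CC$ to $\Hy^3$ by $\zeta\mapsto(e^\zeta,\delta|e^\zeta|)$. By \eqref{cosh} and
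Proposition \ref{schur}, the continuous functions
$$
\big(|2\sinh(\zeta/2)|^2+4\delta^2\cosh^2(r/2)\big)^{-it}
$$
are symbols on the group $\CC$ with uniformly bounded Schur norms. As $\CC$ is amenable, \eqref{easy}
bounds the corresponding convolution operators on $L^p(\Xi;S_p)$. These symbols converge to $k_{it}$
boundedly and almost everywhere as $\delta\to0$, and the bound passes to the limit by Fatou's lemma.

For $F(\rho)=\int_\R a(r)e^{i\rho r}dr$, let $F_\pm(\rho)=\int_{\pm r>0}a(r)e^{i\rho r}dr$ be its Riesz
projections. Convolution by $P_{it}$ acts in the variable $\rho$ only, by
\begin{equation}\label{riesz}
(P_{it}*F)(\rho)=4\pi^2\big(F_+(\rho-t)+F_-(\rho+t)\big),
\end{equation}
so it is bounded too.
\end{proof}

Fix a smooth radial function $\beta$ on $\R^2$ which equals $1$ for $|\xi|\le3$ and vanishes for
$|\xi|\ge4$. For a function $\phi$ on $\Xi$, set
\begin{equation}\label{sing}
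F(\rho):=\rho\,\beta(\rho/2,0)\,\phi(\rho,0),\qquad
\CS_t\phi(\rho,n):=\delta_{n,0}\,1_{|\rho|\le4}\,\frac{F_+(\rho-t)+F_-(\rho+t)}{\rho}.
\end{equation}
The operator $\CS_t$ is bounded on $L^2(\mu)$. It turns out to be the only source of unboundedness on
$L^p$.

\begin{lemma}\label{decomp}
Let $p\ge2$ and $t\in[1,2]$. There are a bounded operator $\CR_t$ on $L^2(\mu)$ and a scalar $\gamma_t$
such that, for all even $h\in C_c^\infty(\C^*)$,
$$
\CB(|y|^{2it}h)=\CR_t(\CB h)+\gamma_t\,\CS_t(\CB h).
$$
Both $|\gamma_t|$ and the norm of $\CR_t\otimes\mathrm{id}$ on $L^p(\mu;S_p)$ are bounded independently
of $t$.
\end{lemma}

\begin{proof}
For kernels $a$ and $\kappa$ on $\Xi$, write
$$
[a,\kappa]\,u(\xi):=\int_\Xi a(\xi+\xi')\,\kappa(\xi-\xi')\,u(\xi')\,d\xi'.
$$
If $u$ is even, then $[a,\kappa]u=[\kappa,a]u$. If $a$ is the restriction of a function in
$C_c^\infty(\R^2)$, expanding $a$ as a Fourier integral shows that, on $L^p(\Xi,d\xi;S_p)$,
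\begin{equation}\label{wiener}
\|[a,\kappa]\|\le\|a\|_{A(\R^2)}\,\|\kappa*\cdot\|,
\end{equation}
where $A(\R^2)$ is the Fourier algebra. In the same way, convolution by $a\kappa$ has norm at most the
right-hand side.

Let $\phi=\CB h$ and $u=|\xi|^2\phi$, and suppose first that $\Re s>0$. Put
$\kappa^j=\beta(2^{-j}\cdot)\kappa_s$ for $j\ge0$ and $d^j=\kappa^j-\kappa^{j-1}$ for $j\ge1$. By Lemma
\ref{kappa}, $d^j$ extends to a smooth function on $\R^2$ supported in $\{2^j\le|\xi|\le2^{j+2}\}$.
Telescoping in Lemma \ref{formula} gives
\begin{equation}\label{para}
\CB(|y|^{2s}h)=\gamma(s)\Big([\kappa^0,\kappa^0]u+\sum_{j\ge1}[d^j,\kappa^j+\kappa^{j-1}]u\Big).
\end{equation}

The kernel of the first term is supported in $\{|\xi|,|\xi'|\le4\}$. So this term vanishes for
$|\xi|>4$, and we may replace $u$ in it by $u_0=\beta(\cdot/2)u$. The function
$r=\beta(\cdot/8)(\kappa^0-P_s)$ is smooth and compactly supported, and $\kappa^0=P_s+r$ on
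$\{|\xi|\le24\}$. Hence, for $|\xi|\le4$,
$$
[\kappa^0,\kappa^0]u=[r,\kappa^0+P_s]u_0+[P_s,P_s]u_0.
$$
The last term is supported in $\{n=0\}$, where we have the partial fraction decomposition
$$
P_s(\rho+\rho')P_s(\rho-\rho')=\frac{\pi s}{\rho\rho'}\big(P_s(\rho-\rho')-P_s(\rho+\rho')\big).
$$
Since the function $F$ of \eqref{sing} is odd, it follows that
$[P_s,P_s]u_0(\rho,0)=2\pi s\,\rho^{-1}(P_s*F)(\rho)$.

Now fix $\xi\neq0$ and let $s\to it$. In each term, the smooth factor converges in $C_c^\infty$ and the
other factor converges as a distribution. The series in \eqref{para} converges uniformly in $s$: for
large $j$ both factors are uniformly bounded on the support of the integrand, and $u$ decreases rapidly.
In view of \eqref{riesz}, we obtain the announced identity with $\gamma_t=8\pi^3it\,\gamma(it)$ and
$$
\CR_t\phi:=\gamma(it)\Big(1_{|\xi|\le4}\,[r,\kappa^0+P_{it}]u_0
+\sum_{j\ge1}[d^j,\kappa^j+\kappa^{j-1}]u\Big),
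$$
where from now on $s=it$.

To estimate $\CR_t$, let $D_0=\{|\xi|\le1\}$ and $D_k=\{2^{k-1}<|\xi|\le2^k\}$ for $k\ge1$. For
functions supported in $D_k$ we have
$$
\big\||\xi|^2\phi\big\|_{L^p(d\xi)}\le4^{k/p'}\|\phi\|_{L^p(\mu)},\qquad
\|\phi\|_{L^p(\mu)}\le4^{k/p}\|\phi\|_{L^p(d\xi)}.
$$
Together with \eqref{wiener} and Lemma \ref{kappa}(2), this bounds the first term of $\CR_t$.

By Lemma \ref{kappa}(1) and scaling, $\|d^j\|_{A(\R^2)}\le C4^{-j}$. Convolution by $\kappa^j$ is bounded
uniformly in $j$. So $[d^j,\kappa^j+\kappa^{j-1}]$ has norm at most $C4^{-j}$ on $L^p(\Xi,d\xi;S_p)$. Its
kernel is supported where $2^{j-1}\le\max(|\xi|,|\xi'|)\le2^{j+2}$. The block of the series going from
$D_l$ to $D_k$ therefore involves only the indices $j$ with $|j-\max(k,l)|\le2$, and its norm on
$L^p(\mu;S_p)$ is at most
$$
C\,4^{k/p+l/p'-\max(k,l)}\le C\,4^{-|k-l|/p}.
$$
By Young's inequality on $\Z$, the series defines a bounded operator. The case $p=2$ of the same estimate
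gives boundedness on $L^2(\mu)$.
\end{proof}

The singular part $\CS_t$ can be controlled by averaging over $t$, provided that $p<3$.

\begin{proposition}\label{potential}
Let $2<p<3$ and let $\nu$ be an absolutely continuous probability measure on $[1,2]$. Define a function
on $\PSL_2(\C)$, in terms of the lower left entry $c$, by
$$
m_\nu:=\int|c|^{-2it}\,d\nu(t)\quad\text{if }c\ne0,\qquad m_\nu:=0\quad\text{if }c=0.
$$
Then $m_\nu$ is continuous, and
$$
\|T_{m_\nu}\|_{p,\cb}^p\le C\,I(\nu),\qquad I(\nu):=\sup_{x\in\R}\int|x-t|^{2-p}\,d\nu(t).
$$
\end{proposition}

\begin{proof}
Continuity follows from the Riemann--Lebesgue lemma. By (F2) it is enough to consider
$f\in C_c^\infty(\Omega)$. We write the proof for scalar $f$; it is identical for matrix-valued $f$,
because $S_p^n(S_p)$ is again a Schatten class.

Let $\phi=\Op(f)$, which belongs to $L^2(\mu;S_2)\cap L^p(\mu;S_p)$. On $L^2(\mu;S_2)$, the tensor
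extensions of $\CR_t$ and $\CS_t$ act on kernels entry by entry. By \eqref{twist} and Lemma
\ref{decomp},
$$
\Op(|c|^{-2it}f)=U_t\,\big(\CR_t\phi+\gamma_t\CS_t\phi\big)\,U_t,
$$
where $U_t$ is multiplication by $|v|^{-it}$ on $L^2(\C)$. Let $F$ be the $S_p$-valued function
associated with $\phi$ by \eqref{sing}. With $\|\phi\|$ the norm in $L^p(\mu;S_p)$, we get
$$
\|\Op(|c|^{-2it}f)\|^p\le C\|\phi\|^p
+C\int_\R\big(\|F_+(\rho-t)\|_p^p+\|F_-(\rho+t)\|_p^p\big)\,|\rho|^{2-p}\,d\rho.
$$
Integrating against $\nu$ and using Jensen's inequality, we deduce
$$
\|\Op(m_\nu f)\|^p\le C\|\phi\|^p
+C\,I(\nu)\int_\R\big(\|F_+(\rho)\|_p^p+\|F_-(\rho)\|_p^p\big)\,d\rho.
$$
The Riesz projections are bounded on $L^p(\R;S_p)$, and $F$ is supported in $[-8,8]$. So the last
integral is at most $C\int_{-8}^8|\rho|^p\|\phi(\rho,0)\|_p^p\,d\rho\le C\|\phi\|^p$. Since
$I(\nu)\ge1$, Proposition \ref{kirillov} and the Plancherel theorem complete the proof.
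\end{proof}

\subsection{The restriction to lattices}

It remains to show that our symbols, once restricted to a lattice, reproduce the function $i^{|g|}$ on
free subgroups. Let $E_{12},E_{21}$ be the off-diagonal matrix units, and set
$\mathsf u(x)=1+xE_{21}$ and $\mathsf v(x)=1+xE_{12}$. For an integer $N\ge2$, define
$\iota_N:\F_2\to\SL_2(\Z)$ by
$$
\iota_N(a):=\mathsf u(N^4)\,\mathsf v(N)\,\mathsf u(-N^8),\qquad
\iota_N(b):=\mathsf u(N^{12})\,\mathsf v(N)\,\mathsf u(-N^{16}).
$$

\begin{lemma}\label{embed}
The homomorphism $\iota_N$ is injective, also as a map to $\PSL_2(\Z)$. For each $g\ne e$ there is an
integer $L(g)\ge1$, independent of $N$ and congruent to $|g|$ modulo $4$, such that
$$
\iota_N(g)=N^{L(g)}\big(\pm E_{21}+o(1)\big)\quad\text{as }N\to\infty.
$$
\end{lemma}

\begin{proof}
A reduced word of length $n\ge1$ is mapped to a product
$$
\mathsf u(x_0)\,\mathsf v(\pm N)\,\mathsf u(x_1)\cdots\mathsf v(\pm N)\,\mathsf u(x_n).
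$$
Here $\pm x_0$ and $\pm x_n$ are among the numbers $N^4,N^8,N^{12},N^{16}$. Because the word is reduced,
each other $x_k$ is the difference of two distinct ones. The matrices $\mathsf u(N)$ and $\mathsf v(N)$
generate a free group of rank two, which cannot contain $-1$, and injectivity follows.

We have $x_k=\pm N^{4l_k}(1+o(1))$ with $l_k\in\{1,2,3,4\}$. Furthermore
$\mathsf u(x_k)/x_k\to E_{21}$ and $\mathsf v(\pm N)/N\to\pm E_{12}$. As $E_{21}E_{12}E_{21}=E_{21}$, the
assertion holds with $L(g)=n+4\sum_kl_k$.
\end{proof}

Our main result now follows.

\begin{theorem}\label{main}
Let $1<p<\infty$ and $p\ne2$.
\begin{enumerate}
\item Let $G=\SL_2(\R)\ltimes\Mat_2(\R)$, let $t\in\R\setminus\{0\}$, and set
$$
m(q,v):=\Big(\frac{\|q\|^2+2}{4}\Big)^{it}.
$$
Then $T_m$ is completely bounded on $L^p(\hat G)$. However, $T_{m|_H}$ is unbounded on $L^p(\hat H)$,
both for the lattice $H=\SL_2(\Z)\ltimes\Mat_2(\Z)$ and for the closed subgroup $H=\SL_2(\R)$.
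\item Assume in addition that $3/2<p<3$. Let $G=\PSL_2(\C)$ and let $H$ be the lattice $\PSL_2(\Z[i])$.
There is $m\in C_b(G)$ such that $T_m$ is completely bounded on $L^p(\hat G)$, while $T_{m|_H}$ is
unbounded on $L^p(\hat H)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{fourier}, the symbol $w_i(g)=i^{|g|}$ is not a bounded Fourier multiplier on $\F_2$.
Changing its value at $e$ does not affect this, since $\|T_{\delta_e}\|_p=1$. So (F3) gives the following
criterion: if symbols $n_k$ on $\F_2$ converge pointwise on $\F_2\setminus\{e\}$ to a nonzero multiple of
$w_i$, and $n_k(e)$ stays bounded, then $\|T_{n_k}\|_p\to\infty$.

(1) By \eqref{HS}, $m$ is the inflation of $m_t$. Example \ref{SL2} and Propositions \ref{quant} and
\ref{schur} give
$$
\|T_m\|_{p,\cb}=\|S_{m_t}\|_{p,\cb}<\infty.
$$
The restriction to $\SL_2(\R)$ is $m_t$, which is unbounded by Proposition \ref{fourier}.

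Since $\log(N+1)-\log N\to0$, there are integers $N_k\to\infty$ with $N_k^{2it}\to i$. By Lemma
\ref{embed}, for $g\ne e$,
$$
m_t\big(\iota_{N_k}(g)\big)=4^{-it}N_k^{2itL(g)}(1+o(1))\longrightarrow4^{-it}\,i^{|g|}.
$$
By (F3), the norm of $T_{m|_H}$ for the lattice $H$ dominates the norms of the multipliers with symbols
$m_t\circ\iota_{N_k}$. These tend to infinity by the criterion.

(2) By (F1) we may assume $2<p<3$. For $0<\eta<1$ and $N$ large, let $\nu_{\eta,N}$ be the normalized
Lebesgue measure on
$$
\{t\in[1,2]:|N^{-2it}-i|\le\eta\}.
$$
This set is the trace on $[1,2]$ of a periodic set whose period tends to $0$ and whose density depends
only on $\eta$. For fixed $\eta$, the densities of the measures $\nu_{\eta,N}$ are therefore bounded and
converge weak$^*$ to $1$ in $L^\infty[1,2]$. As $p<3$, the functions $|x-\cdot|^{2-p}$, $x\in\R$, form a
relatively compact subset of $L^1[1,2]$. It follows that
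$$
\lim_{N\to\infty}I(\nu_{\eta,N})=\sup_{x\in\R}\int_1^2|x-t|^{2-p}\,dt\le\frac2{3-p}.
$$
The bound does not depend on $\eta$. We can thus choose $\eta_k\to0$ and $N_k\to\infty$ such that the
measures $\nu_k=\nu_{\eta_k,N_k}$ satisfy $\sup_kI(\nu_k)<\infty$. By Proposition \ref{potential},
\begin{equation}\label{bounded}
\sup_k\|T_{m_{\nu_k}}\|_{p,\cb}<\infty.
\end{equation}

On the other hand, for $g\ne e$, the lower left entry of $\iota_{N_k}(g)$ has modulus
$N_k^{L(g)}(1+o(1))$. Hence
$$
\big|m_{\nu_k}\big(\iota_{N_k}(g)\big)-i^{|g|}\big|\le L(g)\,\eta_k+o(1)\longrightarrow0.
$$
By the criterion and (F3), we conclude that
\begin{equation}\label{unbounded}
\|T_{m_{\nu_k}|_H}\|_p\longrightarrow\infty.
\end{equation}

The symbols $m\in C_b(G)$ with $\|T_m\|_{p,\cb}<\infty$ form a Banach space for the norm
$\|m\|_\infty+\|T_m\|_{p,\cb}$. For each finitely supported $f$ on $H$, the map
$m\mapsto\lambda(m|_H\,f)$ is continuous from this space to $L^p(\hat H)$. If $\|T_{m|_H}\|_p$ were finite
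for every $m$ in the space, the Banach--Steinhaus theorem would bound it by a constant times the norm of
$m$. This contradicts \eqref{bounded} and \eqref{unbounded}.
\end{proof}

\begin{remark}
Part (2) shows that, for $\PSL_2(\C)$ and $p$ in this range, no restriction inequality holds with a
constant independent of the symbol. Its proof uses $p<3$ in an essential way, through the integrability
of $|x|^{2-p}$. We do not know whether restriction to lattices of simple Lie groups holds for $p\ge3$.
Likewise, Theorem \ref{transference} does not decide transference for connected simple Lie groups of
higher rank, or for nonamenable discrete groups without free subgroups.
\end{remark}

\end{document}
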